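\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\Ex}{\mathfrak{E}(n,s)}
\newcommand{\Nn}{\mathrm{N}}
\newcommand{\G}{\Gamma}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\df}[1]{\textbf{#1}}
\DeclareMathOperator{\slk}{sl}
\let\eps=\varepsilon
\let\theta=\vartheta
\let\vn=\varnothing
\let\sm=\smallsetminus

\begin{document}

\title{Andr\'asfai's conjecture and its extremal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many edges can a triangle-free graph on $n$ vertices have if its
independence number is at most $s$? We show that for $n/3<s<n/2$ the answer is
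\[
\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2,
\]
where $k=\lceil s/(3s-n)\rceil$. This proves Andr\'asfai's conjecture from 1962.
We also show that every extremal graph is a blow-up of an Andr\'asfai graph or
a Vega graph, as conjectured by \L uczak, Polcyn, and Reiher, and we obtain a
corresponding stability theorem.
\end{abstract}

\maketitle

\section{Introduction}

Ramsey-Tur\'an theory asks how dense a graph can be when it contains neither a
given clique nor a large independent set (see the survey~\cite{SS}). Its oldest
problem, due to Andr\'asfai~\cite{A}, concerns triangles. Put
\[
\ex(n,s)=\max\bigl\{e(G)\colon |V(G)|=n,\ K_3\nsubseteq G,\ \alpha(G)\le s\bigr\}
\]
and let $\Ex$ be the family of graphs attaining this maximum.

For $s\ge n/2$ the problem is solved by Mantel's theorem. All degrees of the
graphs under consideration are at most $s$, so $\ex(n,s)\le ns/2$, and
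constructions of Brandt~\cite{B10} show that this is asymptotically sharp for
$s\le n/3$. In the remaining range $n/3<s<n/2$ the answer depends on the integer
\begin{equation}\label{eq:k}
k=\Bigl\lceil \frac{s}{3s-n}\Bigr\rceil\ge 2\,,
\quad\text{characterised by}\quad
\frac{k}{3k-1}\le\frac sn<\frac{k-1}{3k-4}\,.
\end{equation}

A \emph{blow-up} of a graph $J$ has a vertex class $V_u$ for each $u\in V(J)$,
and a vertex of $V_u$ is adjacent to a vertex of $V_{u'}$ exactly if
$uu'\in E(J)$. It is \emph{proper} if no class is empty. In the
\emph{Andr\'asfai graph} $\G_k$, defined on $\mathbb Z/(3k-1)\mathbb Z$, two
vertices are adjacent when their difference lies in $\{k,\dots,2k-1\}$. Give
the vertices $1$, $k$, $2k$ classes of size $(k-1)n-(3k-4)s$ and all other
vertices classes of size $3s-n$. The resulting blow-up is triangle-free, has
order $n$ and independence number $s$, and its number of edges is
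\[
g_k(n,s)=\tfrac12k(k-1)n^2-k(3k-4)ns+\tfrac12(3k-4)(3k-1)s^2
\]
(see~\cite[Fact~1.5]{LPR}). Andr\'asfai's conjecture, as formulated by
\L uczak, Polcyn, and Reiher~\cite{LPR}, says that this construction is optimal.

The case $k=2$ is in~\cite{A}. \L uczak, Polcyn, and Reiher settled $k=3$
in~\cite{LPR} and $k=4$ in~\cite{Next}, which covers $s\ge 4n/11$. For
arbitrary $k$ they treated the ratios $s/n$ exceeding $k/(3k-1)$ by at most
$(600k^6)^{-1}$ in~\cite{Vega}. In~\cite{Strong} they announced a proof of the
whole conjecture, based on the structure of an auxiliary graph; to our
knowledge it has not appeared. Our first result is the conjecture for
every~$k$.

\begin{thm}\label{th:main}
If $n/3<s<n/2$ and $k$ is given by~\eqref{eq:k}, then $\ex(n,s)=g_k(n,s)$.
\end{thm}

Describing $\Ex$ requires a second family of graphs. For $i\ge2$ split
$V(\G_i)$ into $C_0=\{0,\dots,i-1\}$, $C_1=\{i,\dots,2i-1\}$, and
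$C_2=\{2i,\dots,3i-2\}$. Add an edge $xy$ on two new vertices and, for
$j=0,1,2$, a vertex $a_j$ joined to $C_j\cup\{x\}$ and a vertex $b_j$ joined
to $C_j\cup\{y\}$. Finally, add the six edges $a_jb_h$ with $j\ne h$. For
$\mu,\nu\in\{0,1\}$ the \emph{Vega graph} $\Upsilon_i^{\mu\nu}$ arises from
this graph by deleting $y$ if $\mu=1$ and deleting $2i-1$ if $\nu=1$. We call
Andr\'asfai and Vega graphs \df{templates}. The \df{rank} of $\G_\ell$ is
$\ell$, and that of $\Upsilon_i^{\mu\nu}$ is $9i-6-\mu-\nu$.

\begin{thm}\label{th:ext}
If $n/3<s<n/2$ and $k$ is given by~\eqref{eq:k}, then every graph in $\Ex$ is
a proper blow-up of a template of rank $k$.
\end{thm}

The blow-ups of these templates with $n$ vertices, independence number at
most~$s$, and $g_k(n,s)$ edges are listed in~\cite[Sections~3 and~4]{Vega}.
Theorem~\ref{th:ext} shows that there are no other extremal graphs, and so
confirms~\cite[Conjecture~5.4]{Vega}. Suppose, for example, that $k\le 9$ or
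$k\not\equiv1,2,3\pmod 9$, so that no Vega graph has rank $k$, and write
$d=3s-n$ and $t=(k-1)n-(3k-4)s$. Up to isomorphism, $\Ex$ then consists of the
blow-ups of $\G_k$ with
\[
|V_0|=|V_k|=t\,,\qquad |V_{2k-1}|,|V_{2k}|\ge t\,,\qquad
|V_{2k-1}|+|V_{2k}|=t+d\,,
\]
whose other classes have size $d$.

The same structure persists in almost extremal graphs.

\begin{thm}\label{th:stab}
For every $\eps>0$ there is an $\eta>0$ with the following property. Let
$(1/3+\eps)n\le s<n/2$, let $k$ be given by~\eqref{eq:k}, and let $G$ be a
triangle-free graph on $n$ vertices with $\alpha(G)\le s$ and
$e(G)\ge\ex(n,s)-\eta n^2$. Then one can delete at most $\eps n$ vertices from
$G$ so as to obtain a spanning subgraph of a proper blow-up of a template of
rank $k-1$ or $k$.
\end{thm}

All three theorems come from one operation on vertex-weighted graphs, which we
call peeling. It lowers the weights of a nearly optimal graph while keeping
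all independent sets under control. A worst counterexample to
Theorem~\ref{th:main} would become still worse by peeling, unless it were
almost regular. An extremal graph becomes almost regular by repeated peeling.
In both situations the Brandt-Thomass\'e theorem~\cite{BT}, in the form proved
in~\cite{Strong}, finishes the argument.

All graphs are finite. We write $\Nn_G(v)$ and $\Nn_G(A)$ for the neighbourhood
of a vertex and of a set, dropping the subscript when possible, and $\cI(G)$
for the family of independent sets of $G$. For functions
$f,g\colon V(G)\to\mathbb R$ and $A\subseteq V(G)$ we put
\[
f(A)=\sum_{v\in A}f(v)
\qquad\text{and}\qquad
\langle f,g\rangle=\sum_{v\in V(G)}f(v)\,g(\Nn(v))\,.
\]
This bilinear form is symmetric. Inequalities between functions are meant
pointwise. From now on an integer $k\ge2$ is fixed, and the constants implied
by $O(\cdot)$ depend only on $k$.

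\section{Defects}

It is convenient to allow real weights and to count the edges that are missing
compared with the bound $ns/2$.

\begin{dfn}
A \df{system} $(G,w,s)$ consists of a triangle-free graph $G$, a function
$w\colon V(G)\to\mathbb R_{\ge0}$, and a real number $s$ such that the
\df{slack} $\slk(I)=s-w(I)$ of every $I\in\cI(G)$ is nonnegative. Its
\df{order} is $n=w(V(G))$ and its \df{defect} is
\[
D=ns-\langle w,w\rangle=\sum_{v\in V(G)}w(v)\slk(\Nn(v))\,.
\]
\end{dfn}

Neighbourhoods are independent, so $D\ge0$. Throughout, $d$, $t$, and $\delta$
denote the following linear forms in $(n,s)$:
\[
d=3s-n\,,\qquad t=s-(k-1)d\,,\qquad \delta=kd-s\,.
\]
They satisfy
\begin{equation}\label{eq:forms}
d=t+\delta\,,\qquad s=kt+(k-1)\delta\,,\qquad n=(3k-1)t+(3k-4)\delta\,,
\end{equation}
and $2g_k(n,s)=ns-t\delta$. If all weights are $1$, then
$\langle w,w\rangle=2e(G)$. Hence the upper bound in Theorem~\ref{th:main} is
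the inequality $D\ge t\delta$.

Multiplying $w$ and $s$ by some $c>0$ multiplies $n,d,t,\delta$ by $c$ and $D$
by $c^2$. We call a system \df{normal} if $d=1$ and $t,\delta\ge0$. In this
case $s\in[k-1,k]$, the numbers $t$ and $\delta$ are the distances from $s$ to
the ends of this interval, and $n=3s-1\ge2$.

The rest of this section deals with systems of small defect. We need two known
results. The first is the strengthening of the Brandt-Thomass\'e theorem due
to \L uczak, Polcyn, and Reiher~\cite[Theorem~1.2]{Strong}.

\begin{thm}\label{th:BT}
Let $H$ be a maximal triangle-free graph. Suppose that for every
$m\in\{1,2,3,4\}$ and all $x_1,\dots,x_{3m}\in V(H)$, not necessarily distinct,
some vertex is adjacent to $x_i$ for more than $m$ indices $i$. Then $H$ is a
proper blow-up of a template. \qed
\end{thm}

The second explains the definition of the rank. For Andr\'asfai graphs one
takes $\omega=1$. For Vega graphs the weights come from~\cite{BT} and are
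displayed in~\cite[Section~4.1]{Vega}.

\begin{fact}\label{f:omega}
Every template $J$ of rank $\ell$ is triangle-free and has a positive weight
function $\omega$ with $\omega(V(J))=3\ell-1$ and $\omega(\Nn_J(u))=\ell$ for
all $u\in V(J)$. \qed
\end{fact}

\begin{fact}\label{f:avg}
If $H$ is a proper blow-up of a template of rank $\ell$ and
$w\colon V(H)\to\mathbb R_{\ge0}$, then
\[
\min_{v}w(\Nn_H(v))\le\frac{\ell}{3\ell-1}\,w(V(H))\le\max_{v}w(\Nn_H(v))\,.
\]
\end{fact}

\begin{proof}
Let $J$ be the template and pick a vertex $v_u$ from each class $V_u$. Then
\[
\sum_u\omega(u)\,w(\Nn_H(v_u))=\sum_u w(V_u)\,\omega(\Nn_J(u))=\ell\,w(V(H))\,,
\]
and the coefficients $\omega(u)$ add up to $3\ell-1$.
\end{proof}

\begin{lemma}\label{l:reg}
Let $0<\xi<1/(12k)$ and let $(G,w,s)$ be a normal system with $D\le\xi^2$.
There are a set $U\subseteq V(G)$ with $w(U)\le\xi$ and an $\ell\in\{k-1,k\}$
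with $|s-\ell|\le12k\xi$ such that $G-U$ is a spanning subgraph of a proper
blow-up of a template of rank $\ell$.
\end{lemma}

\begin{proof}
The set $U=\{v\colon\slk(\Nn(v))>\xi\}$ satisfies $\xi w(U)\le D$, whence
$w(U)\le\xi$. Add edges to $G-U$ until a maximal triangle-free graph $H$ is
reached. The neighbourhoods in $H$ are independent in $G$, so
\[
n/3=s-1/3<s-2\xi\le w(\Nn_H(v))\le s\qquad\text{for all }v\in V(H)\,.
\]
In particular, the weights of any $3m$ neighbourhoods add up to more than
$m\,w(V(H))$, and some vertex lies in more than $m$ of them. By
Theorem~\ref{th:BT} the graph $H$ is a proper blow-up of a template, say of
rank $\ell$. Fact~\ref{f:avg} gives
\[
(3\ell-1)(s-2\xi)\le\ell n
\qquad\text{and}\qquad
\ell(n-\xi)\le(3\ell-1)s\,.
\]
Since $(3\ell-1)s-\ell n=\ell-s$, we get $|\ell-s|\le6\xi\ell\le\ell/2$. This
shows first $\ell\le2s\le2k$ and then $|\ell-s|\le12k\xi<1$. As
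$s\in[k-1,k]$, it follows that $\ell\in\{k-1,k\}$.
\end{proof}

\section{Cores}

Suppose that $X$ and $Y$ are disjoint independent sets of size $s=\alpha(G)$ in
a graph $G$ on $n<3s$ vertices. A lemma of Hajnal~\cite{H}, applied to $G-X$,
shows that the maximum independent sets avoiding $X$ have a common core of at
least $3s-n$ vertices. We need a version for sets that are only close to
maximum. It is a weighted form of the matching
argument~\cite[Lemma~2.2]{LPR} on which the symmetrisations
in~\cite{LPR,Next} rest.

Given a normal system, let $\cP$ be the set of probability distributions $\pi$
on $V(G)$ with $\pi\le2w$. This set is convex and compact, and it contains
$w/n$.

\begin{lemma}\label{l:core}
Let $X$ and $Y$ be disjoint independent sets of slack at most $1/6$ in a normal
system $(G,w,s)$. Then there is some $\pi\in\cP$ such that
\[
\pi(Z)\ge1-2\slk(Z)\qquad\text{for every $Z\in\cI(G)$ with $Z\cap X=\vn$}\,.
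\]
\end{lemma}

\begin{proof}
Put $H=G-X$. Choose $K\in\cI(H)$ maximising $m=w(K)-w(\Nn_H(K))$ and set
$R=\Nn_H(K)$. Comparing $K$ with $Y$ we find
\[
m\ge2w(Y)-\bigl(n-w(X)\bigr)\ge3s-n-\tfrac12=\tfrac12\,.
\]

For each $T\subseteq R$ the neighbourhood of $K\sm\Nn_H(T)$ in $H$ is contained
in $R\sm T$. So the choice of $K$ implies $w(T)\le w(K\cap\Nn_H(T))$. By the
weighted form of Hall's theorem there are numbers $f(uv)\ge0$, indexed by the
edges $uv$ with $u\in R$ and $v\in K$, whose sum at each $u\in R$ is $w(u)$ and
whose sum at each $v\in K$ is at most $w(v)$. Define
$\beta(v)=w(v)-\sum_uf(uv)$ for $v\in K$ and $\beta(v)=0$ for all other
vertices. Then $0\le\beta\le w$ and $\beta(K)=m$, so $\pi=\beta/m$ belongs
to~$\cP$.

Now let $Z\in\cI(H)$. Every edge from $Z\cap R$ to $K$ ends in $K\sm Z$, whence
\[
w(Z\cap R)\le w(K\sm Z)-\beta(K\sm Z)\,.
\]
The set $(Z\sm R)\cup K$ is independent and therefore
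\[
s\ge w(Z)-w(Z\cap R)+w(K\sm Z)\ge w(Z)+\beta(K\sm Z)\,.
\]
Thus $1-\pi(Z)=\beta(K\sm Z)/m\le2\slk(Z)$.
\end{proof}

\section{Peeling}

We measure the possible failure of $D\ge t\delta$ by the least number
$\gamma\ge0$ such that $D\ge t\delta-\gamma d^2$ holds for all systems with
$d>0$. As $t\delta\le d^2/4$, this number exists and is at most $1/4$.

\begin{dfn}
The \df{surplus} of a system is
\[
Q=D-t\delta+\gamma d^2=P(n,s)-\langle w,w\rangle\,,
\]
where $P$ denotes the quadratic form $P(n,s)=ns-t\delta+\gamma d^2$.
\end{dfn}

Every system has nonnegative surplus. For $d>0$ this is the definition
of~$\gamma$, and for $d\le0$ it follows from $\delta\le0\le t$. We do not know
in advance that the extreme value $\gamma$ is attained, so we shall study
systems of small surplus. It is essential that none of the estimates depends
on the number of vertices.

With a normal system we associate the numbers
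\[
L=(k-1)\delta+\gamma
\qquad\text{and}\qquad
\Lambda=(3k-4)\delta+3\gamma\,,
\]
which satisfy $0\le L\le k$ and $0\le\Lambda\le3k$.

\begin{fact}\label{f:P}
For a normal system and all real $a$, $b$ we have
\begin{equation}\label{eq:taylor}
P(n+a,s+b)=P(n,s)+2a(s-L)+2b\Lambda+P(a,b)\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:values}
d(\Lambda,L)=\delta\,,\qquad t(\Lambda,L)=\gamma\,,\qquad
\delta(\Lambda,L)=\delta-\gamma\,,
\end{equation}
and
\begin{equation}\label{eq:gain}
P(\Lambda,L)=\Lambda L-\gamma(D-Q)\,.
\end{equation}
\end{fact}

\begin{proof}
By~\eqref{eq:forms} and $d=1$ the partial derivatives of $P$ at $(n,s)$ are
\begin{align*}
\partial_nP&=s-(k-1)\delta+kt-2\gamma=2(s-L)\,,\\
\partial_sP&=n+(3k-4)\delta-(3k-1)t+6\gamma=2\Lambda\,.
\end{align*}
This proves~\eqref{eq:taylor}. Direct substitution gives~\eqref{eq:values},
and together with $1-\delta=t$ it yields
\[
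P(\Lambda,L)-\Lambda L=-\gamma(\delta-\gamma)+\gamma\delta^2
=-\gamma(t\delta-\gamma)=-\gamma(D-Q)\,.\qedhere
\]
\end{proof}

Fix a constant $M=M(k)\ge1$ with $P(1,\sigma)\le M$ for all $\sigma\in[0,1]$.
For the rest of this section, let $0<\theta\le1/6$ and let $(G,w,s)$ be a
normal system with
\[
Q\le\theta^2\,.
\]

\L uczak, Polcyn, and Reiher find large independent sets in a minimal
counterexample by attaching a few new vertices to given independent sets
(see~\cite[Lemma~3.4]{Next}). We use the same idea with an arbitrary
distribution of new vertices. For a probability distribution $p$ on $\cI(G)$
and a set $X\subseteq V(G)$ write
\[
\slk(p)=\sum_{I\in\cI(G)}p(I)\slk(I)
\qquad\text{and}\qquad
p_X=\sum_{I\in\cI(G),\ I\cap X=\vn}p(I)\,.
\]

\begin{lemma}\label{l:attach}
If $L-\slk(p)>M\theta$, then there is some $X\in\cI(G)$ with
\[
\slk(X)\le\theta
\qquad\text{and}\qquad
\Lambda p_X\ge L-\slk(p)-M\theta\,.
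\]
\end{lemma}

\begin{proof}
For each $I\in\cI(G)$ add a new vertex $x_I$ with neighbourhood $I$ and weight
$\theta p(I)$. The resulting weighted graph $(G^+,w^+)$ is triangle-free, has
total weight $n+\theta$, and satisfies
\[
\langle w^+,w^+\rangle=\langle w,w\rangle+2\theta\bigl(s-\slk(p)\bigr)\,.
\]
Let $\sigma\in[0,1]$ be minimal such that $(G^+,w^+,s+\sigma\theta)$ is a
system. By~\eqref{eq:taylor} its surplus equals
\[
Q+2\theta\bigl(\sigma\Lambda-L+\slk(p)\bigr)+\theta^2P(1,\sigma)\,.
\]
This is nonnegative, while $Q+\theta^2P(1,\sigma)\le2M\theta^2$. Consequently,
\[
\sigma\Lambda\ge L-\slk(p)-M\theta>0\,.
\]
In particular $\sigma>0$, so some independent set of $G^+$ has weight exactly
$s+\sigma\theta$. Let $X$ be its intersection with $V(G)$. It can contain $x_I$
only if $I\cap X=\vn$, and hence $s+\sigma\theta\le w(X)+\theta p_X$. In other
words, $0\le\slk(X)\le\theta(p_X-\sigma)$, which gives both
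$\slk(X)\le\theta$ and $p_X\ge\sigma$.
\end{proof}

The minimax theorem combines the cores belonging to the various sets $X$ into
a single distribution, which puts substantial mass on every independent set of
small slack.

\begin{lemma}\label{l:minimax}
Put $L'=L-(M+1)\theta$. There is some $\pi\in\cP$ such that
\begin{equation}\label{eq:pi}
\Lambda\pi(Z)\ge L'-(1+2\Lambda)\slk(Z)\qquad\text{for every }Z\in\cI(G)\,.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $L'>0$, since otherwise any $\pi\in\cP$ will do. By the minimax
theorem it suffices to find, for each probability distribution $p$ on $\cI(G)$,
some $\pi\in\cP$ with
\begin{equation}\label{eq:game}
\Lambda\sum_{I\in\cI(G)}p(I)\pi(I)\ge L'-(1+2\Lambda)\slk(p)\,.
\end{equation}
If $L-\slk(p)\le M\theta$, the right side is negative and there is nothing to
prove. Otherwise let $X$ be the set provided by Lemma~\ref{l:attach}.

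Because of $L-\slk(X)\ge L-\theta>M\theta$ we can apply that lemma once more,
now to the distribution $q$ concentrated on $X$. We obtain $Y\in\cI(G)$ with
$\slk(Y)\le\theta$ and $\Lambda q_Y>0$. The latter means that $Y$ is disjoint
from $X$. So Lemma~\ref{l:core} supplies some $\pi\in\cP$ with
$\pi(I)\ge1-2\slk(I)$ for all $I\in\cI(G)$ avoiding $X$. Thus
\[
\Lambda\sum_{I\in\cI(G)}p(I)\pi(I)\ge\Lambda p_X-2\Lambda\slk(p)
\ge L-M\theta-(1+2\Lambda)\slk(p)\,,
\]
and~\eqref{eq:game} follows.
\end{proof}

To peel the system is to subtract a multiple of $\pi$ from $w$. This plays the
r\^ole that deleting one vertex from each class of a mould plays
in~\cite{Next}. Put
\[
\tau=\frac1{12k}\,,
\]
so that $2\tau\Lambda\le1/2$ and $\tau(1+2\Lambda)\le1$. Note that $\tau$ does
not depend on $\theta$.

\begin{prop}\label{p:peel}
There is a system $(G,w',s')$ on the same graph whose parameters $t'$,
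$\delta'$, and $Q'$ satisfy
\begin{enumerate}
\item[(i)] $w'\ge(1-2\tau\Lambda)w$;
\item[(ii)] $t'=t-\tau\gamma+O(\theta)$ and
$\delta'=\delta-\tau(\delta-\gamma)+O(\theta)$;
\item[(iii)] $Q'+\tau^2\gamma D=O(\theta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $L'$ and $\pi$ from Lemma~\ref{l:minimax} and set
\[
w'=w-\tau\Lambda\pi\,,\qquad s'=s-\tau L'\,.
\]
Clause~(i) follows from $\pi\le2w$ and shows that $w'\ge0$. For every
$Z\in\cI(G)$ we have, by~\eqref{eq:pi},
\[
w'(Z)\le s-\slk(Z)-\tau L'+\tau(1+2\Lambda)\slk(Z)\le s'\,.
\]
So $(G,w',s')$ is a system. Its order is $n'=n-\tau\Lambda$, and
therefore~\eqref{eq:values} implies~(ii).

For~(iii) let $r=\sum_v\pi(v)\slk(\Nn(v))\ge0$. Then $\langle\pi,w\rangle=s-r$.
Applying~\eqref{eq:pi} to the sets $\Nn(v)$ and averaging with respect to $\pi$
we get $\Lambda\langle\pi,\pi\rangle\ge L'-(1+2\Lambda)r$. Hence
\begin{align*}
\langle w',w'\rangle
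&=\langle w,w\rangle-2\tau\Lambda(s-r)+\tau^2\Lambda^2\langle\pi,\pi\rangle\\
&\ge\langle w,w\rangle-2\tau\Lambda s+\tau^2\Lambda L'
+\tau\Lambda r\bigl(2-\tau(1+2\Lambda)\bigr)\\
&\ge\langle w,w\rangle-2\tau\Lambda s+\tau^2\Lambda L'\,.
\end{align*}
On the other hand,~\eqref{eq:taylor} gives
\[
P(n',s')=P(n,s)-2\tau\Lambda(s-L)-2\tau\Lambda L'+\tau^2P(\Lambda,L')\,.
\]
We subtract and use $Q\le\theta^2$, $L-L'=O(\theta)$, and~\eqref{eq:gain} to
obtain
\begin{align*}
Q'&\le Q+2\tau\Lambda(L-L')+\tau^2\bigl(P(\Lambda,L')-\Lambda L'\bigr)\\
&=\tau^2\bigl(P(\Lambda,L)-\Lambda L\bigr)+O(\theta)
=-\tau^2\gamma D+O(\theta)\,.
\end{align*}
Since $Q'$ and $\gamma D$ are nonnegative, this proves~(iii).
\end{proof}

\section{Extremal systems}

For Andr\'asfai's conjecture it is enough to peel once.

\begin{proof}[Proof of Theorem~\ref{th:main}]
In view of the construction in the introduction, it suffices to show that
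$\gamma=0$. Assume $\gamma>0$ and let $\theta\in(0,1/6]$ satisfy
$\theta^2\le\gamma/2$. By the minimality of $\gamma$ and by scaling there is a
system with $d=1$ and $Q\le\theta^2$. It satisfies
$t\delta=D+\gamma-Q\ge\gamma/2$ and $t+\delta=1$. So it is normal and
\begin{equation}\label{eq:far}
\min\{t,\delta\}\ge\gamma/2\,.
\end{equation}

Proposition~\ref{p:peel}(iii) and $Q'\ge0$ yield $\gamma D=O(\theta)$. Thus, if
$\theta$ was chosen small enough, Lemma~\ref{l:reg} applies with
$\xi=\gamma/(25k)$. It shows that $s$ is within $12\gamma/25$ of $k-1$ or $k$,
which contradicts~\eqref{eq:far}.
\end{proof}

Now that $\gamma=0$, peeling keeps $t$ fixed and multiplies $\delta$ by
$1-\tau$, up to small errors. Iterating it drives the defect $t\delta+Q$
towards zero. Meanwhile the proportions of weight that a vertex can lose decay
geometrically, so every vertex keeps a fixed share of its original weight.

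\begin{lemma}\label{l:stab}
For every $\eps>0$ there is a $\zeta=\zeta(k,\eps)>0$ such that each normal
system $(G,w,s)$ with $Q\le\zeta$ has a set $U\subseteq V(G)$ with
$w(U)\le\eps$ for which $G-U$ is a spanning subgraph of a proper blow-up of a
template of rank $k-1$ or $k$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of normal systems $(G_m,w_m,s_m)$ whose surpluses
tend to zero and none of which has such a set $U$. Passing to a subsequence we
may assume that their parameters $t$ and $\delta$ converge to some $a$ and $b$
with $a+b=1$. If $ab=0$, the defects $t\delta+Q$ tend to zero and
Lemma~\ref{l:reg} gives a contradiction. So $a,b>0$. For $i\ge0$ put
\[
b_i=(1-\tau)^ib
\qquad\text{and}\qquad
c_i=\prod_{h=0}^{i-1}\Bigl(1-\frac{b_h}{2(a+b_h)}\Bigr)\,.
\]
All factors are at least $1/2$ and $\sum_hb_h/(a+b_h)\le b/(a\tau)$. Hence
$c=\inf_ic_i$ is positive.

We claim that for every fixed $i$ there are systems $(G_m,w_m^i,s_m^i)$,
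defined for all large $m$, such that $w_m^i\ge c_iw_m$ and whose parameters
satisfy
\begin{equation}\label{eq:lim}
(t,\delta,Q)\longrightarrow(a,b_i,0)\qquad\text{as }m\to\infty\,.
\end{equation}
For $i=0$ we take the given systems. Suppose the claim holds for $i$. When $m$
is large, dividing $w_m^i$ and $s_m^i$ by $d=t+\delta$ produces a normal
system, and the surpluses of these systems tend to zero. Apply
Proposition~\ref{p:peel} to them with suitable $\theta_m\to0$, and multiply the
results by $d$ again. By~(ii), (iii), and $\gamma=0$ the new systems
satisfy~\eqref{eq:lim} with $b_{i+1}$ in place of $b_i$. By~(i) each weight
gets multiplied by at least
\[
1-\frac{3k-4}{6k}\cdot\frac{\delta}{d}\,,
\]
which exceeds $1-b_i/(2(a+b_i))$ for large $m$. This proves the claim.

Put $\xi=\min\{c\eps,1/(13k)\}$ and fix $i\ge1$ with $ab_i/(a+b_i)^2<\xi^2$.
For large $m$ the system $(G_m,w_m^i,s_m^i)$ satisfies $t,\delta>0$, $d\le1$,
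and $D=t\delta+Q\le\xi^2d^2$. After division by $d$, Lemma~\ref{l:reg} gives a
set $U$ with $w_m^i(U)\le\xi d\le\xi$ such that $G_m-U$ has the required form.
But $w_m(U)\le\xi/c\le\eps$, contrary to the choice of the sequence.
\end{proof}

The two remaining theorems follow by giving all vertices the same weight. Let
$n$, $s$, and $k$ be as in~\eqref{eq:k}, put $d=3s-n$, and let $G$ be a
triangle-free graph on $n$ vertices with $\alpha(G)\le s$. Then $(G,1/d,s/d)$
is a normal system, and by Theorem~\ref{th:main} and $\gamma=0$ its surplus is
\begin{equation}\label{eq:unit}
2\bigl(\ex(n,s)-e(G)\bigr)/d^2\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:ext}]
For $G\in\Ex$ the surplus~\eqref{eq:unit} vanishes. So Lemma~\ref{l:stab}
applies with $\eps=1/(2d)$, and the resulting set $U$ has to be empty. Thus $G$
is a spanning subgraph of a proper blow-up $H$ of a template of rank
$\ell\in\{k-1,k\}$. Since $H$ is triangle-free and
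$\alpha(H)\le\alpha(G)\le s$, the extremality of $G$ forces $G=H$. Finally,
Fact~\ref{f:avg} gives $\ell n/(3\ell-1)\le s$, and by~\eqref{eq:k} this
excludes $\ell=k-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stab}]
The assumption on $s$ gives $d\ge3\eps n$ and $k\le\lceil1/(6\eps)\rceil$. The
surplus~\eqref{eq:unit} is therefore at most $2\eta/(9\eps^2)$. Choose $\eta$
so small that this is at most $\zeta(k,\eps)$ for each of the finitely many
possible values of $k$. Lemma~\ref{l:stab} then provides the desired set, which
has at most $\eps d\le\eps n$ vertices.
\end{proof}

\end{document}
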